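# Log-concave maximum likelihood on arbitrary graphs: existence, consistency and exact minimax rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the densities that factor into log-concave potentials over the cliques of a graph with clique number $k$. For every graph, we show that the maximum likelihood estimator exists and is unique almost surely if and only if $n\ge k+1$. This proves a conjecture of Kubjas, Kuznetsova, Robeva, Semnani and Sodomaco. The estimator is consistent, also under misspecification, and it is minimax optimal up to constants in squared Hellinger distance. The rate is $n^{-4/5}$ for $k=1$, $n^{-2/3}(\log n)^{1/3}$ for $k=2$, and $n^{-2/(k+1)}$ for $k\ge3$. For complete graphs, this closes the logarithmic gap in ordinary log-concave density estimation in every dimension $d\ge2$.

## 1. Introduction

Let $G$ be a graph on $\{1,\dots,d\}$ with maximal cliques $V_1,\dots,V_t$ and clique number $k=\max_i|V_i|$. Let $\mathcal F_G$ be the set of upper semicontinuous probability densities on $\mathbb R^d$ of the form
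$$f(x)=\prod_{i=1}^t\psi_i(x_{V_i}),\qquad \psi_i\text{ log-concave}.$$
The maximum likelihood estimator (MLE) $\hat f_n$ maximizes $\sum_{l=1}^n\log f(X_l)$ over $\mathcal F_G$. We write $P\phi=\int\phi\,dP$ and $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$.

### Previous results

Kubjas, Kuznetsova, Robeva, Semnani and Sodomaco [KKRSS] introduced this model. Their Theorem 4.1 shows that for *chordal* $G$ the MLE exists and is unique almost surely when $n\ge k+1$. They conjectured that this extends to every graph. They proved consistency when $G$ is a disjoint union of cliques, and gave no rates.

For complete $G$, the class $\mathcal F_G$ consists of all log-concave densities. Here existence is due to Cule, Samworth and Stewart [CSS], and a general projection theory to Dümbgen, Samworth and Schuhmacher [DSS]. The following bounds on the worst-case $h^2$-risk are known.

- Kim and Samworth [KS] proved minimax lower bounds of order $n^{-4/5}$ for $d=1$ and $n^{-2/(d+1)}$ for $d\ge2$.
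- They bounded the risk of the MLE by $O(n^{-4/5})$, $O(n^{-2/3}\log n)$ and $O(n^{-1/2}\log n)$ for $d=1,2,3$.
- Kur, Dagan and Rakhlin [KDR] proved $O(n^{-2/(d+1)}\log n)$ for $d\ge4$, and expressed the belief that the logarithm is redundant. Han [H] obtained related bounds, also with logarithmic factors.

### New results

Call a probability measure on $\mathbb R^d$ *nondegenerate* if, for each $i$, its marginal on $\mathbb R^{V_i}$ is not supported in an affine hyperplane.

**Theorem 1.** *Let $G$ be any graph and let $P$ have a finite first moment.*

*(a) If $P$ is nondegenerate, then $P\log f$ has a unique maximizer $f_P$ over $\mathcal F_G$. Otherwise the supremum is $+\infty$ and is not attained.*

*(b) If $P$ is nondegenerate and $P_m\to P$ in the Wasserstein distance $W_1$, then $P_m$ is eventually nondegenerate and $f_{P_m}\to f_P$ in $L_1$.*

Apply (a) to an empirical measure with arbitrary positive weights. For a sample from any density, the MLE exists and is unique almost surely if $n\ge k+1$, and it never exists if $n\le k$. This proves the conjecture and shows that the threshold is exact.

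Empirical measures converge almost surely in $W_1$, so (b) gives $\hat f_n\to f_P$ almost surely for every graph. If $P$ has a density $f_0\in\mathcal F_G$, then $f_P=f_0$.

**Theorem 2.** *Put*
$$\rho_k(n)=\begin{cases}n^{-4/5},&k=1,\\ n^{-2/3}(\log n)^{1/3},&k=2,\\ n^{-2/(k+1)},&k\ge3.\end{cases}$$
*There are constants $c_d,C_d>0$ such that, for every graph $G$ on $d$ vertices with clique number $k$ and every $n\ge k+1$,*
$$c_d\,\rho_k(n)\le\inf_{\tilde f_n}\sup_{f_0\in\mathcal F_G}\mathbb E\,h^2(\tilde f_n,f_0)\le\sup_{f_0\in\mathcal F_G}\mathbb E\,h^2(\hat f_n,f_0)\le C_d\,\rho_k(n).$$
*The infimum is over all estimators based on $n$ independent observations from $f_0$.*

Thus the clique number determines the rate. For example, trees, grids and cycles of length at least four all have the bivariate rate. We do not optimize the dependence of the constants on $d$.

The upper bounds for all $k\ge2$ and the lower bound for $k=2$ are new even for complete graphs. In particular, a logarithm is necessary in the plane, and none is needed in any other dimension. The case $k=1$ and the lower bounds for $k\ge3$ follow directly from [KS].

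### Methods and credit

Theorem 1 follows the compactness scheme of [DSS]. Chordality is avoided by subtracting a tangent plane from each potential, after which the potentials cannot cancel one another.

For $k\ge4$ we use the reduction to convex sets from [CDSS, KDR, H], with a weighting that removes the logarithm.

For $k=2,3$ we prove a new entropy bound, Proposition 7. It uses the logarithmic Laplace transform, as in Klartag [Kl], and its self-concordance, observed by Bubeck and Eldan [BE]. The resulting count of ellipsoids is in the spirit of the area-sensitive bounds of Arya, da Fonseca and Mount [AFM].

**Conventions.** $B(x,r)$ is a closed Euclidean ball and $B_r=B(0,r)$. Convex functions take values in $(-\infty,\infty]$, and "closed" means lower semicontinuous. Constants $C$, and those implied by $\lesssim$ and $\asymp$, depend only on the dimension unless stated otherwise. The suprema that we integrate are over closed convex sets or functions. These form standard Borel spaces with Borel evaluation maps, so the suprema are universally measurable.

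## 2. Control of the potentials

To allow affine changes of variables, we generalize slightly. Let $\pi_i:\mathbb R^d\to\mathbb R^{k_i}$, $1\le i\le t$, be linear maps with orthonormal rows. Let $\mathcal F_\pi$ be the set of densities $\exp(-\sum_i\varphi_i\circ\pi_i)$ with each $\varphi_i$ closed and convex.

For the coordinate projections onto the cliques, $\mathcal F_\pi=\mathcal F_G$. Indeed, closing the potentials changes their product only on a null set, and two upper semicontinuous log-concave densities that agree almost everywhere are equal. An invertible affine map takes $\mathcal F_\pi$ to another class of this form, with the same $t$ and $k_i$.

For $M\ge1$ put
$$\mathcal F_\pi(M)=\{f\in\mathcal F_\pi:\ e^{-M}\mathbf 1_{B_{1/M}}(x)\le f(x)\le e^{M-|x|/M}\text{ for all }x\}.$$

**Lemma 3.** *Let $r,\kappa,L>0$. Let $Q$ be a probability measure with mean zero such that*
$$Q\{x:\theta\cdot\pi_ix>r\}\ge1/\kappa\quad\text{for all $i$ and all unit vectors }\theta.\tag{1}$$
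*There is $M=M(d,r,\kappa,L)$ such that every $f\in\mathcal F_\pi$ with $Q\log f\ge-L$ lies in $\mathcal F_\pi(M)$ and can be written as*
$$\log f(x)=a+g\cdot x-\sum_iu_i(\pi_ix).\tag{2}$$
*Here the $u_i\ge0$ are closed and convex, and $|a|,\ |g|,\ \sup_{B_r}u_i\le M$.*

*Proof.* In this proof, constants may also depend on $r,\kappa,L$.

If a convex set $K\subset\mathbb R^{k_i}$ omits a point of $B_r$, separation and (1) give $Q\{\pi_ix\notin K\}\ge1/\kappa$. Since $f>0$ holds $Q$-almost everywhere, each $\varphi_i$ is therefore finite on $B_r$. Subtracting a supporting affine function at $0$ from each $\varphi_i$ gives (2), with $u_i\ge0$ and $u_i(0)=0$.

For $y\in B_r$, apply the same observation to $K=\{u_i<u_i(y)\}$. It gives $u_i(y)\le\kappa\,Q(u_i\circ\pi_i)$. Put $S=\sum_iQ(u_i\circ\pi_i)$. Then $Q\log f=a-S$, so $S<\infty$. By convexity,
$$\sum_iu_i(\pi_ix)\le\kappa S|x|/r\qquad(x\in B_r).$$
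The average of $e^{g\cdot x}$ over a centered ball is at least $1$. Hence $1=\int f\ge e^{a-1}\operatorname{vol}B_{r/(1+\kappa S)}$, and so
$$S-L\le a\le C+d\log(1+\kappa S).$$
This bounds $S$ and $|a|$. The inequality $1\ge e^{a-\kappa S}\int_{B_r}e^{g\cdot x}dx$ then bounds $|g|$. In particular, $f\ge e^{-b}$ on $B_r$ for a constant $b$.

It remains to prove the upper envelope. For any $x$, log-concavity gives $f\ge(e^{-b}f(x))^{1/2}$ on $B(x/2,r/2)$, so $f(x)\le C$. If $f(x)\ge e^{-b-1}$, then $f\ge e^{-b-1}$ on $\operatorname{conv}(B_r\cup\{x\})$, which forces $|x|<R$ for a constant $R$. Thus $\log f\le\log f(0)-1$ on the sphere of radius $R$. By concavity, $\log f(x)\le\log f(0)-|x|/R$ outside it. ∎

**Lemma 4.** *Let $f\in\mathcal F_\pi(M)$.*

*(a) We can write $f=e^{M-U}$, where $U=\sum_iu_i\circ\pi_i$, the $u_i\ge0$ are closed and convex, and $U(x)\ge|x|/M$.*

*(b) For $\Lambda\ge\Lambda_0$ there is a density $f^\Lambda=e^{M-W}\in\mathcal F_\pi$ with $f^\Lambda\ge e^{-C/\Lambda}f$. Here $W=\sum_iw_i\circ\pi_i$, the $w_i\ge0$ are convex and $\Lambda$-Lipschitz, and $W(x)\ge|x|/(2M)$. The constants $\Lambda_0$ and $C$ depend only on $d,t,M$.*

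*Proof.* (a) Write $U=M-\log f=\sum_i\varphi_i\circ\pi_i$, and let $x^*$ minimize $U$. Each $\varphi_i$ is finite near $0$. The subdifferential sum and chain rules [R, Theorems 23.8, 23.9] therefore give $p_i\in\partial\varphi_i(\pi_ix^*)$ with $\sum_i\pi_i^{\mathsf T}p_i=0$. Take
$$u_i(y)=\varphi_i(y)-\varphi_i(\pi_ix^*)-p_i\cdot(y-\pi_ix^*)+U(x^*)/t.$$

(b) Since $U\le2M$ on $B_{1/M}$, also $u_i\le2M$ on $B_{1/M}$. Put
$$u_i^\Lambda(y)=\min_z\{u_i(z)+\Lambda|y-z|\},\qquad U^\Lambda=\sum_iu_i^\Lambda\circ\pi_i\le U.$$
Each $u_i^\Lambda$ is nonnegative, convex and $\Lambda$-Lipschitz.

Suppose $U^\Lambda(x)\le s$ with $s>0$. Then $\pi_ix=y_i+z_i$, where $\sum_iu_i(y_i)\le s$ and $|z_i|\le s/\Lambda$. With $\delta=Ms/\Lambda$ we have $z_i/\delta\in B_{1/M}$, so convexity gives
$$U\Big(\frac x{1+\delta}\Big)\le\frac{s+2tM\delta}{1+\delta}=\frac{\lambda s}{1+\delta},\qquad\lambda=1+\frac{2tM^2}\Lambda.$$
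It follows that $|x|\le M\lambda s$. Hence $U^\Lambda(x)\ge|x|/(2M)$ for large $\Lambda$.

It also follows that $\operatorname{vol}\{U^\Lambda\le s\}\le e^{dMs/\Lambda}\nu(\lambda s)$, where $\nu(s)=\operatorname{vol}\{U\le s\}\le Cs^d$. For large $\Lambda$, therefore,
$$\int e^{-U^\Lambda}\le\int_0^\infty e^{-s+dMs/\Lambda}\nu(\lambda s)\,ds\le\int_0^\infty e^{-s+Cs/\Lambda}\nu(s)\,ds\le\int e^{-U}+\frac{C'}\Lambda.$$
So $Z=\int e^{M-U^\Lambda}$ lies in $[1,1+C/\Lambda]$. Take $W=U^\Lambda+\log Z$, absorbing $\log Z$ into the first summand. ∎

## 3. Proof of Theorem 1

Every $f\in\mathcal F_G$ is bounded, so $P\log f<\infty$. Suppose that $\theta\cdot x_{V_i}=b$ holds $P$-almost surely for some $\theta\ne0$. The densities proportional to $\exp(-\|x\|_1-s|\theta\cdot x_{V_i}-b|)$ lie in $\mathcal F_G$. Their normalizing integrals tend to $0$ as $s\to\infty$, so the likelihood is unbounded. From now on let $P$ be nondegenerate.

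**Claim.** *Let $P_m\to P$ in $W_1$, and let $f_m\in\mathcal F_G$ satisfy $\liminf P_m\log f_m>-\infty$. Then, along a subsequence, $f_m\to f\in\mathcal F_G$ in $L_1$ and $P\log f\ge\limsup P_m\log f_m$.*

The means converge, so by translating we may assume that they are all zero.

Condition (1) holds for all large $m$ with common $r,\kappa$. Otherwise there would be an index $i$, integers $m_j\to\infty$ and unit vectors $\theta_j\to\theta$ with $P_{m_j}\{\theta_j\cdot\pi_ix>1/j\}<1/j$. The portmanteau theorem would give $P\{\theta\cdot\pi_ix>0\}=0$. Since $P$ has mean zero, this contradicts nondegeneracy. In particular, $P_m$ is eventually nondegenerate.

Write $f_m$ as in (2). Pass to a subsequence along which $a_m\to a$, $g_m\to g$, and each $u_{m,i}$ epi-converges to a closed convex function $u_i\ge0$, which is finite on $B_r$. Then $\liminf u_{m,i}(y_m)\ge u_i(y)$ whenever $y_m\to y$, and $u_{m,i}\to u_i$ pointwise off the boundary of $\operatorname{dom}u_i$ [RW, Theorems 7.6, 7.17].

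Thus $f_m$ converges almost everywhere to $f(x)=\exp(a+g\cdot x-\sum_iu_i(\pi_ix))$. The common envelope in Lemma 3 gives convergence in $L_1$, so $f\in\mathcal F_G$. Skorokhod's representation and Fatou's lemma give $\liminf P_m(u_{m,i}\circ\pi_i)\ge P(u_i\circ\pi_i)$. This proves the claim.

(a) A product of Laplace densities has finite log-likelihood. The claim, applied to $P_m=P$ and a maximizing sequence, therefore gives a maximizer. If $f_1\ne f_2$ were both maximizers, then $\int\sqrt{f_1f_2}<1$. The normalization of $\sqrt{f_1f_2}$ would be an element of $\mathcal F_G$ with larger likelihood.

(b) Translate so that $P$ has mean zero. By Lemma 3, $f_P\in\mathcal F_\pi(M)$ for some $M$. Since $\log f_P^\Lambda$ is Lipschitz,
$$\liminf_mP_m\log f_{P_m}\ge\lim_mP_m\log f_P^\Lambda=P\log f_P^\Lambda\ge P\log f_P-C/\Lambda.$$
Let $\Lambda\to\infty$. By the claim, every subsequence of $(f_{P_m})$ has a further subsequence converging to a maximizer for $P$. That maximizer is $f_P$. ∎

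## 4. The upper bound for $k=1$ and $k\ge4$

If $k=1$, then $\hat f_n$ is the product of the univariate log-concave MLEs. Since $h^2$ is subadditive over products, the bound follows from [KS].

Let $k\ge2$. Hellinger distance is affine invariant and the MLE is equivariant. We may therefore work in a class $\mathcal F_\pi$ and assume that $f_0$ has mean zero and identity covariance. Note that $t\le2^d$. Write $P_0$ for the true law and $P_n$ for the empirical measure. Since $h^2\le2$, we may assume that $n$ is large.

**Lemma 5.** *There is $M=M(d)$ such that $\mathbb P\{\hat f_n\notin\mathcal F_\pi(M)\}\lesssim1/n$.*

*Proof.* Log-concave densities with mean zero and identity covariance satisfy
$$C^{-1}\mathbf 1_{B_{1/9}}(x)\le f_0(x)\le e^{C-|x|/C};$$
see [KS] or [S, §3.1]. Hence $P_0(\log f_0)^2\lesssim1$. Also, for some $\kappa=\kappa(d)$, we have $P_0\{\theta\cdot x>1/18\}\ge2/\kappa$ for all unit $\theta\in\mathbb R^d$.

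Apply Chebyshev's inequality and the Vapnik–Chervonenkis inequality for half-spaces. For some $L=L(d)$, with probability $1-O(1/n)$,
$$|\bar X|\le1/72,\qquad P_n\log f_0\ge-L,\qquad\inf_\theta P_n\{\theta\cdot x>1/18\}\ge1/\kappa.$$
On this event $P_n\log\hat f_n\ge-L$. Apply Lemma 3 to the centered sample with $r=1/36$, and translate back. ∎

Fix this $M$. When using the representations in Lemma 4, we complete each $\pi_i$ to $k$ orthonormal rows. All potentials then become functions on $\mathbb R^k$.

The next lemma is a weighted form of the chaining bounds in [KDR, H].

**Lemma 6.** *Let $k\ge4$. Let $(Y_l,\xi_l)$, $1\le l\le n$, be i.i.d. in $\mathbb R^k\times[-1,1]$, with $\mathbb E(\xi_1\mid Y_1)=0$. Suppose that $n\,\mathbb E|\xi_1|\mathbf 1_A(Y_1)\le m\operatorname{vol}(A\cap B_1)$ for all Borel sets $A$. Then, with $K$ ranging over closed convex sets,*
$$\mathbb E\sup_K\Big|\sum_l\xi_l\mathbf 1_K(Y_l)\Big|\lesssim m^{(k-1)/(k+1)}.$$

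*Proof.* If $m\le1$, use the bound $n\mathbb E|\xi_1|\lesssim m$. Otherwise choose $J\ge0$ with $2^J\asymp m^{2/(k+1)}$. We may restrict to $K\subset B_1$.

Put $H_j=2^{j(k-1)/2}$. By Bronshtein's theorem [VW, Corollary 2.7.9], we can choose sets $K_j^-\subset K\subset K_j^+$ with $\operatorname{vol}(K_j^+\setminus K_j^-)\le2^{-j}$ from a list of at most $e^{CH_j}$ pairs. Write
$$\mathbf 1_K=\mathbf 1_{K_0^+}+\sum_{j=1}^J(\mathbf 1_{K_j^+}-\mathbf 1_{K_{j-1}^+})-\mathbf 1_{K_J^+\setminus K}.$$
At level $j$ we obtain at most $e^{CH_j}$ centered sums of bounded variables, each of variance $\lesssim m2^{-j}$. By Bernstein's inequality, their expected maximum is $\lesssim\sqrt{m2^{-j}H_j}+H_j$.

The last term contributes at most $\sum_l|\xi_l|\mathbf 1_{K_J^+\setminus K_J^-}(Y_l)$. By Bernstein's inequality again, the expected maximum of this is $\lesssim m2^{-J}+H_J$.

Since $k>3$, the bounds increase geometrically in $j$. Their sum is $\lesssim m^{(k-1)/(k+1)}$. ∎

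**Proof of the upper bound for $k\ge4$.** We start with the standard mixture inequality [G, Chapter 4]. On $\{f_0>0\}$ put $L_f=\log(1+f/f_0)$. Since $1+y\ge2\sqrt y$, we have $P_nL_{\hat f_n}\ge\log2$. Since $\log y\le2(\sqrt y-1)$,
$$P_0L_f-\log2\le-h^2\big(\tfrac{f+f_0}2,f_0\big)\le-\tfrac1{16}h^2(f,f_0).$$
Hence $h^2(\hat f_n,f_0)\le16(P_n-P_0)L_{\hat f_n}$.

For $f=e^{M-U}$ as in Lemma 4(a), we have
$$L_f(x)=\sum_{s=1}^\infty\Psi_{s,x}\Big(\sum_i\big(u_i(\pi_ix)\wedge s\big)\Big),\qquad\Psi_{s,x}(z)=\mathbf 1_{\{|x|\le Ms\}}\int_{s-1}^s\frac{\mathbf 1_{\{y>z\}}\,e^{M-y}}{e^{M-y}+f_0(x)}\,dy.$$
Indeed, for $y\le s$, the condition $y>U(x)$ is unchanged by truncating the $u_i$ at $s$, and it implies $|x|\le Ms$. The function $\Psi_{s,x}$ has Lipschitz constant at most
$$\ell_s(x)=\mathbf 1_{\{|x|\le Ms\}}\min\{1,e^{M+1-s}/f_0(x)\}.$$

Let $\sigma_l$ be independent random signs. The contraction principle [LT, §4.2] states that $\mathbb E\sup_z\sum_l\sigma_l\phi_l(z_l)\le\mathbb E\sup_z\sum_l\sigma_l\lambda_lz_l$ when $\phi_l$ is $\lambda_l$-Lipschitz and $z$ ranges over a bounded set. Use symmetrization, this principle, and the identity $u\wedge s=s-\int_0^s\mathbf 1_{\{u\le y\}}dy$. They bound the expected supremum of $P_n-P_0$ applied to the $s$-th term by
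$$\frac{2s}n\sum_{i=1}^t\mathbb E\sup_K\Big|\sum_l\sigma_l\ell_s(X_l)\mathbf 1_K(\pi_iX_l)\Big|.$$

Now $\ell_sf_0\le e^{M+1-s}\mathbf 1_{B_{Ms}}$. Lemma 6 therefore applies with $Y_l=\pi_iX_l/(Ms)$, $\xi_l=\sigma_l\ell_s(X_l)$ and $m=Cns^de^{-s}$. Together with Lemma 5, this gives
$$\mathbb E\,h^2(\hat f_n,f_0)\lesssim\frac1n+\frac1n\sum_{s\ge1}s\,(ns^de^{-s})^{(k-1)/(k+1)}\lesssim n^{-2/(k+1)}.\qquad∎$$

## 5. An entropy bound in dimensions two and three

In this section $k\in\{2,3\}$. An $\varepsilon$-bracket is a set $\{\phi:\phi_-\le\phi\le\phi_+\}$ with $\|\phi_+-\phi_-\|_2\le\varepsilon$. For $R\ge1$ put
$$\gamma_2(R)=\sqrt{\log(2R)},\qquad\gamma_3(R)=R^{1/4}.$$

**Proposition 7.** *Let $\Lambda\ge1$ and $\varepsilon>0$. Consider the functions $u\wedge1$ on $B_1\subset\mathbb R^k$, where $u\ge0$ is convex and $\Lambda$-Lipschitz on $\mathbb R^k$. They are covered by at most $\exp(C\gamma_k(\Lambda)\varepsilon^{-k/2})$ $\varepsilon$-brackets in $L_2(B_1)$.*

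We first cover the Legendre transforms, one dyadic range of slopes at a time. We then convert this cover into brackets. Both steps depend on the volume of the region where the function is steep.

Let $\mathcal K$ be the set of closed convex functions $v:\mathbb R^k\to[0,1]\cup\{\infty\}$ whose domain $K_v$ lies in $B_1$ and has nonempty interior. Let $v^*(p)=\max_x(p\cdot x-v(x))$, and let $s_v$ be the support function of $K_v$. Then
$$s_v-1\le v^*\le s_v,\qquad|v^*(p)|\le1+|p|.\tag{3}$$

### 5.1 Steep sets

Put $b=20+8k$. For an integer $j\ge0$ and $0<\eta\le8$, define
$$T_j(v,\eta)=\{y:\text{there are }x,x'\in B(y,b\eta)\text{ with }x\in K_v\text{ and }v(x')\ge v(x)+2^j\eta\}.$$

**Lemma 8.** *For each $v\in\mathcal K$ there are numbers $a_j\ge0$, with $a_0=1$ and $\sum_ja_j\le2$, such that for all $j\geq 0$ and $0<\eta\le8$,*
$$\operatorname{vol}T_j(v,\eta)\lesssim\eta+2^{-j}a_j.$$

*Proof.* The part outside $K_v$ lies in $(K_v+B_{b\eta})\setminus K_v$. This has volume $\lesssim\eta$ by Steiner's formula.

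Let $y\in K_v\cap T_j(v,\eta)$, with witnesses $x,x'$. Either $v(x')\ge v(y)+2^{j-1}\eta$ or $v(x)\le v(y)-2^{j-1}\eta$. In the second case, convexity gives $v(2y-x)\ge v(y)+2^{j-1}\eta$. So in both cases $v\ge v(y)+2^{j-1}\eta$ somewhere in $B(y,b\eta)$.

This ball lies in the convex hull of the points $y+\lambda\theta$, where $\lambda=\sqrt k\,b\eta$ and $\theta\in\{\pm e_1,\dots,\pm e_k\}$. Hence $v(y+\lambda\theta)\ge v(y)+2^{j-1}\eta$ for one such $\theta$.

The points $y\in K_v$ with $y+\lambda\theta\notin\operatorname{int}K_v$ have volume $\lesssim\eta$. For the others, convexity gives $\partial_\theta v(y+\lambda\theta)\ge c2^j$, where $\partial_\theta$ is the one-sided directional derivative and $c=1/(2\sqrt k\,b)$. So the required volume is $\lesssim\eta+2^{-j}a_j'$, where
$$a_j'=2^j\sum_\theta\operatorname{vol}\{x\in\operatorname{int}K_v:\partial_\theta v(x)\ge c2^j\}.$$
On each line, a convex function with values in $[0,1]$ has total increase at most $1$. Therefore
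$$\sum_ja_j'\lesssim\sum_\theta\int_{\operatorname{int}K_v}(\partial_\theta v)_+\lesssim1.$$
Divide the $a_j'$ by a constant so that they sum to at most $1$, and then increase the first term to $1$. ∎

### 5.2 Refining a cover of the Legendre transforms

Put $A_0=B_1$, and $A_j=B_{2^j}\setminus B_{2^{j-1}}$ for $j\ge1$.

**Lemma 9.** *Let $v\in\mathcal K$, $j\ge0$, $0<\eta\le8$ and $\tau=2^j\eta$. The convex functions $w$ with $|w-v^*|\le3\tau$ on $B_{2^{j+1}}$ can be split into at most*
$$\exp\big(C\eta^{-k/2}(\eta+2^{-j}a_j)^{1/2}\big)$$
*classes, so that functions in the same class differ by at most $\tau/2$ on $A_j$.*

*Proof.* Put $R=2^j$ and
$$F(p)=\log\int_{K_v}e^{(p\cdot x-v(x))/\tau}dx+\frac{8|p|^2}{R^2}.$$
Let $X$ have the log-concave density proportional to the integrand, with mean $\mu(p)\in K_v$ and covariance $\Sigma(p)$. Then
$$\nabla F(p)=\frac{\mu(p)}\tau+\frac{16p}{R^2},\qquad\nabla^2F(p)=\frac{\Sigma(p)}{\tau^2}+\frac{16I}{R^2}.$$
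Write $\|q\|_p^2=q^{\mathsf T}\nabla^2F(p)q$ and $E(p,r)=\{p+q:\|q\|_p\le r\}$.

Fradelizi's inequality [F] says that the maximum of a log-concave density on $\mathbb R^k$ is at most $e^k$ times its value at the mean. Here it reads
$$v^*(p)\le p\cdot\mu(p)-v(\mu(p))+k\tau.\tag{4}$$

*Step 1: the norms vary slowly.* Put $Y=(X-\mu(p))/\tau$. A real log-concave variable $\xi$ satisfies $\mathbb E\xi^4\le C(\mathbb E\xi^2)^2$. By Cauchy–Schwarz, for an absolute constant $C_0\ge1$,
$$|D^3F(p)[q,z,z]|=|\mathbb E(q\cdot Y)(z\cdot Y)^2|\le C_0\|q\|_p\|z\|_p^2.$$
Consequently
$$\Big|\frac d{ds}\|q\|_{p+sq}^{-1}\Big|\le\frac{C_0}2,\qquad\Big|\frac d{ds}\log\|z\|_{p+sq}\Big|\le\frac{C_0}2\|q\|_{p+sq}.$$
Let $c_0=1/(2C_0)$, and suppose that $\|q\|_p\le c_0$ and $0\le s\le1$. The first inequality gives $\|q\|_{p+sq}\le1/C_0$. The second then gives
$$\tfrac12\|z\|_p\le\|z\|_{p+sq}\le2\|z\|_p\quad\text{for all }z.\tag{5}$$

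*Step 2: $v^*$ is nearly affine on $E(p,c_0)$.* Let $\|q\|_p\le c_0$. The definition of $v^*$, together with (4) at $p$ and at $p+q$, gives
$$q\cdot\mu(p)-k\tau\le v^*(p+q)-v^*(p)\le q\cdot\mu(p+q)+k\tau.$$
By (5), $q\cdot(\mu(p+q)-\mu(p))\le\tau\int_0^1\|q\|_{p+sq}^2ds\le4\tau$. So $v^*$ is within $(k+4)\tau$ of an affine function on $E(p,c_0)$.

*Step 3: counting ellipsoids.* Let $A^+=A_j+B_{R/4}$. Since $\|q\|_p\ge4|q|/R$, we have $E(p,c_0)\subset A^+\subset B_{5R/4}$ for $p\in A_j$. For $p\in A^+$, the point $\tau\nabla F(p)$ is within $20\eta$ of $\mu(p)$.

If $j\ge1$ and $p\in A^+$, then $|p|\ge R/4$. For $x'=\mu(p)+8k\eta\,p/|p|$, inequality (4) gives
$$v(x')\ge p\cdot x'-v^*(p)\ge v(\mu(p))+2k\tau-k\tau\ge v(\mu(p))+\tau.$$
Hence $\tau\nabla F(A^+)\subset T_j(v,\eta)$. If $j=0$, then $\tau\nabla F(A^+)$ lies in a ball of constant radius, and $a_0=1$. In both cases,
$$\operatorname{vol}\big(\tau\nabla F(A^+)\big)\lesssim\eta+2^{-j}a_j.$$

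Suppose that $p_1,\dots,p_N\in A_j$ and that the ellipsoids $E(p_l,c_0/10)$ are disjoint. By (5), the integral of $\sqrt{\det\nabla^2F}$ over each of them is $\gtrsim1$. The map $\nabla F$ is injective, so Cauchy–Schwarz and a change of variables give
$$N\lesssim\int_{A^+}\sqrt{\det\nabla^2F}\le\big(\operatorname{vol}A^+\cdot\operatorname{vol}\nabla F(A^+)\big)^{1/2}\lesssim\eta^{-k/2}(\eta+2^{-j}a_j)^{1/2}.$$

Take a maximal such family. For each $p\in A_j$, the ellipsoid $E(p,c_0/10)$ meets some $E(p_l,c_0/10)$. Applying (5) twice gives $\|p-p_l\|_{p_l}\le4c_0/10+c_0/10$. So the ellipsoids $E(p_l,c_0/2)$ cover $A_j$.

*Step 4: splitting.* On $E(p_l,c_0)$, subtract from $w$ the affine function of Step 2 and divide by $\tau$. After an affine change of variables, this is a convex function on $B_1$ bounded in absolute value by $k+7$. Such functions are uniformly Lipschitz on $B_{1/2}$. By the Arzelà–Ascoli theorem, they split into a bounded number of classes of uniform diameter at most $1/2$ on $B_{1/2}$. Take the common refinement of these splittings over $l=1,\dots,N$. ∎

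For an integer $J\ge0$, define a pseudometric on $\mathcal K$ by
$$D_J(v,\tilde v)=\sup_{|p|\le2^J}\frac{|v^*(p)-\tilde v^*(p)|}{\max(1,|p|)^{1/2}}.$$
Given $\varepsilon>0$, we write
$$\eta_j=\varepsilon2^{-j/2},\qquad\tau_j=2^j\eta_j=\varepsilon2^{j/2}.$$

**Lemma 10.** *If $\varepsilon^22^J\le2$, then $\mathcal K$ splits into at most $\exp(C\gamma_k(2^J)\varepsilon^{-k/2})$ classes of $D_J$-diameter at most $\varepsilon$.*

*Proof.* First let $\varepsilon$ and $J$ be arbitrary. Consider a class of $D_{J+1}$-diameter at most $2\varepsilon$, and fix $v$ in it. For $0\le j\le J$, every member $\tilde v$ satisfies $|\tilde v^*-v^*|\le3\tau_j$ on $B_{2^{j+1}}$.

If $\eta_j>8$, then by (3) any two transforms already differ by at most $4\cdot2^j\le\tau_j/2$ on $A_j$. For the other $j$, apply Lemma 9. The common refinement has classes of $D_J$-diameter at most $\varepsilon$. The logarithm of their number is at most a constant times
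$$\sum_{j=0}^J\Big(\eta_j^{-(k-1)/2}+\varepsilon^{-k/2}2^{j(k-2)/4}\sqrt{a_j}\Big)\lesssim\Big(\frac{2^{J/2}}\varepsilon\Big)^{(k-1)/2}+\gamma_k(2^J)\,\varepsilon^{-k/2}.\tag{6}$$
Here we used Cauchy–Schwarz and $\sum_ja_j\le2$.

By (3), the whole of $\mathcal K$ has $D_{J+m}$-diameter at most $4\cdot2^{(J+m)/2}$. This is at most $2^m\varepsilon$ for large $m$. Starting there, apply the refinement with parameters $(2^m\varepsilon,J+m)$ for decreasing $m$, down to $m=0$.

The costs decay geometrically as $m$ grows, so their sum is at most a constant times the right side of (6). Finally, if $\varepsilon^22^J\le2$, the first term on that side is $\lesssim2^{J(k-2)/4}\varepsilon^{-k/2}$, so the second term absorbs it. ∎

### 5.3 Proof of Proposition 7

A single bracket suffices when $\varepsilon\ge(\operatorname{vol}B_1)^{1/2}$. It is therefore enough to construct the stated number of $C\varepsilon$-brackets for $0<\varepsilon\le1$.

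Set aside the constant function $1$. For any other $u\wedge1$, let $v=u$ on $\{x\in B_1:u(x)\le1\}$, and let $v=\infty$ elsewhere. Then $v\in\mathcal K$. The function $\max_{|p|\le\Lambda}(p\cdot x-v^*(p))$ lies between $u$ and $v$. Replacing $u$ by it changes neither $v$ nor $u\wedge1$ on $B_1$. So we may assume that
$$u(x)=\max_{|p|\le\Lambda}(p\cdot x-v^*(p)).\tag{7}$$

Let $J\ge0$ be the least integer with $2^J\ge\min(\Lambda,\varepsilon^{-2})$. Lemma 10 splits our functions into at most $\exp(C\gamma_k(\Lambda)\varepsilon^{-k/2})$ classes. We show that each class lies in one bracket. Fix a member $u$, let $\tilde u$ be any other member, and let $v,\tilde v$ correspond to them.

For every $j\ge0$ with $\tau_j\le1$, we claim that
$$|v^*(p)-\tilde v^*(p)|\le\tau_j+4\eta_j|p|\qquad(|p|\le\Lambda).\tag{8}$$
For $|p|\le2^J$, this follows from $\varepsilon\le\tau_j$ and $\varepsilon\sqrt{|p|}=\sqrt{\tau_j\eta_j|p|}$.

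If $2^J<|p|\le\Lambda$, then $2^{-J}\le\varepsilon^2\le\eta_j$. By (3), on the sphere of radius $2^J$ we have $|s_v-s_{\tilde v}|\le1+\varepsilon2^{J/2}\le3$. Homogeneity and (3) then give $|v^*(p)-\tilde v^*(p)|\le1+3\cdot2^{-J}|p|\le4\eta_j|p|$. This proves (8).

Insert (8) into (7), writing $4\eta_j|p|=\max_{|z|\le4\eta_j}p\cdot z$. Using the minimax theorem for the lower bound, we obtain
$$\min_{B(x,4\eta_j)}u-\tau_j\le\tilde u(x)\le\max_{B(x,4\eta_j)}u+\tau_j.\tag{9}$$

Let $T_j'=T_j(v,\eta_j)\cup\{x:1-4\eta_j<|x|\le1\}$. If $x\in B_1\setminus T_j'$, then $B(x,4\eta_j)\subset B_1$, and there are two possibilities:

- The ball $B(x,4\eta_j)$ misses $K_v$, so $u>1$ on it.
- The ball lies in $K_v$, and $u=v$ oscillates by at most $\tau_j$ on it.

In either case, (9) gives $|\tilde u(x)\wedge1-u(x)\wedge1|\le2\tau_j$.

For each $x\in B_1$, use the least $j$ with $\tau_j\le1$ and $x\notin T_j'$. If there is none, use the trivial bound $1$. Since $\tau_{j+1}^2=2\tau_j^2$, we obtain
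$$|\tilde u\wedge1-u\wedge1|^2\le\beta^2:=4\varepsilon^2+8\sum_{j:\tau_j\le1}\tau_j^2\,\mathbf 1_{T_j'}.$$
The function $\beta\ge0$ does not depend on $\tilde u$. By Lemma 8,
$$\int_{B_1}\beta^2\lesssim\varepsilon^2+\sum_{j:\tau_j\le1}\varepsilon^22^j(\eta_j+2^{-j}a_j)=\varepsilon^2\Big(1+\sum_{j:\tau_j\le1}(\tau_j+a_j)\Big)\lesssim\varepsilon^2.$$
The bracket with endpoints $(u\wedge1)\pm\beta$ is therefore as required. ∎

## 6. The upper bound for $k=2,3$

We keep the normalization of Section 4. Let $\Lambda=1/\rho_k(n)$. Let $\mathcal S$ consist of $f_0$ and the densities $f^\Lambda$ of Lemma 4(b), for $f\in\mathcal F_\pi(M)$. Let $H(\varepsilon)$ be the logarithm of the least number of $\varepsilon$-brackets in $L_2(\mathbb R^d)$ covering their square roots. We claim that
$$H(\varepsilon)\lesssim\gamma_k(\Lambda)\,\varepsilon^{-k/2}.\tag{10}$$

Decomposing into layers as in Section 4,
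$$\sqrt{f^\Lambda(x)}=\sum_{s\ge1}\mathbf 1_{\{|x|\le2Ms\}}\Phi_s\Big(\sum_i\big(w_i(\pi_ix)\wedge s\big)\Big),\qquad\Phi_s(z)=\frac12\int_{s-1}^s\mathbf 1_{\{y>z\}}e^{(M-y)/2}dy.$$
Each $\Phi_s$ is nonincreasing, with Lipschitz constant $\lesssim e^{-s/2}$.

The function $y\mapsto w_i(2Msy)/s$ is $2M\Lambda$-Lipschitz. Apply Proposition 7 to it with accuracy $\varepsilon e^{s/4}$. This gives brackets of width $\lesssim s^{1+d/2}e^{-s/4}\varepsilon$ for the $s$-th term, and only one bracket is needed when $s$ is large.

Summing over $s$ gives brackets of width $\lesssim\varepsilon$. The logarithm of their number is $\lesssim\gamma_k(\Lambda)\sum_s(\varepsilon e^{s/4})^{-k/2}$. This proves (10).

We now use Theorem 1 of Wong and Shen [WS]. There are universal constants $c_1,\dots,c_4>0$ with the following property. If
$$\int_{\varepsilon^2/2^8}^{\sqrt2\varepsilon}\sqrt{H(y/c_3)}\,dy\le c_4\sqrt n\,\varepsilon^2,\tag{11}$$
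then, outside an event of probability at most $4e^{-c_2n\varepsilon^2}$, every $f\in\mathcal S$ with $h(f,f_0)\ge\varepsilon$ has $P_n\log(f/f_0)<-c_1\varepsilon^2$.

By (10), condition (11) holds once $\varepsilon^{2+k/2}\ge C\gamma_k(\Lambda)/n$. We have
$$\rho_2(n)^{3/2}=\frac{\sqrt{\log n}}n\asymp\frac{\gamma_2(1/\rho_2(n))}n,\qquad\rho_3(n)^{7/4}=n^{-7/8}=\frac{\gamma_3(1/\rho_3(n))}n.$$
So (11) holds with $\varepsilon^2=A\rho_k(n)$, for a large constant $A$.

Suppose that $\hat f_n\in\mathcal F_\pi(M)$. Lemma 4(b) gives $\hat f_n^\Lambda\ge e^{-C\rho_k(n)}\hat f_n$, and hence
$$h^2(\hat f_n^\Lambda,\hat f_n)\le C\rho_k(n),\qquad P_n\log(\hat f_n^\Lambda/f_0)\ge-C\rho_k(n).$$
Take $A\ge C/c_1$. Outside the exceptional event, the second inequality forces $h(\hat f_n^\Lambda,f_0)<\varepsilon$. The triangle inequality and Lemma 5 now give
$$\mathbb E\,h^2(\hat f_n,f_0)\lesssim\rho_k(n)+n^{-1}+e^{-c_2An\rho_k(n)}\lesssim\rho_k(n).\qquad∎$$

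## 7. The lower bound

Let $V$ be a clique of size $k$. For every upper semicontinuous log-concave density $g$ on $\mathbb R^V$, the density $g(x_V)\prod_{j\notin V}\mathbf 1_{[0,1]}(x_j)$ lies in $\mathcal F_G$. The extra coordinates carry no information about $g$, and marginalization decreases Hellinger distance. So the minimax risk over $\mathcal F_G$ is at least the minimax risk for log-concave densities on $\mathbb R^k$.

For $k\ne2$, the lower bounds of [KS] finish the proof. It remains to treat log-concave densities on $\mathbb R^2$. Minimax risk is nonincreasing in $n$, so we may take $n$ large. We use a density that vanishes very slowly at a parabolic boundary, so that about $\log n$ scales contribute equally to the risk.

**The base density.** Put $\alpha=1/\log n$, $\delta(x,y)=y-x^2$, and
$$D=\{(x,y):0\le x\le1,\ x^2\le y\le2\},\qquad g=\delta^\alpha\mathbf 1_D,\qquad Z=\int g\asymp1.$$
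The Hessian of $\log\delta$ is the quadratic form
$$(a,b)\mapsto-\frac{2a^2}\delta-\frac{(b-2xa)^2}{\delta^2}.$$
It is negative definite on $\{\delta>0\}$, and uniformly so on the square $Q=[\frac18,\frac38]\times[\frac12,\frac34]$. On $Q$ we have $\frac14<\delta<1$.

For $j\ge0$ and $0\le l<2^j$, put $\xi=l2^{-j}$ and
$$L_{j,l}(x,y)=(\xi+2^{-j}x,\ \xi^2+2^{1-j}\xi x+4^{-j}y).$$
This affine map has determinant $8^{-j}$, and $\delta\circ L_{j,l}=4^{-j}\delta$. The sets $L_{j,l}Q$ lie in the interior of $D$. They are pairwise disjoint, because the value of $\delta$ determines $j$ and the first coordinate then determines $l$.

**The perturbations.** Use only the indices $j$ with $8^j\le n\alpha^2$. There are $\asymp\log n$ of them. Put
$$m_j=\lceil(n\alpha^28^{-j})^{1/6}\rceil.$$
Split $Q$ into $m_j^2$ equal squares $S$, with lower left corners $z_S$. Fix a smooth function $\psi\ne0$ with compact support in $(0,\frac14)^2$ and $\int\psi=0$. For $\nu=(j,l,S)$ and a small absolute constant $c>0$, define $b_\nu$ by
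$$b_\nu(L_{j,l}z)=c\,\alpha\,4^{-j\alpha}m_j^{-2}\,\psi\big(m_j(z-z_S)\big).$$
These functions have integral zero and disjoint supports. Their number is
$$N=\sum_j2^jm_j^2\gtrsim(\log n)(n\alpha^2)^{1/3}=(n\log n)^{1/3}.$$
For $\sigma\in\{0,1\}^N$, put $f_\sigma=Z^{-1}(g+\sum_\nu\sigma_\nu b_\nu)$.

**Log-concavity.** On $Q$ we have
$$f_\sigma\circ L_{j,l}=Z^{-1}4^{-j\alpha}\delta^\alpha(1+\beta),\qquad\|\beta\|_{C^2(Q)}\le Cc\,\alpha.$$
For small $c$, this function is positive, and the Hessian of $\alpha\log\delta+\log(1+\beta)$ is negative definite. Elsewhere $f_\sigma=g/Z$. So $\log f_\sigma$ is smooth with negative definite Hessian throughout the interior of $D$. Also, $f_\sigma$ is continuous on $D$ and has integral $1$. It is therefore an upper semicontinuous log-concave density.

**Separation.** Since $4^j\le n$, we have $e^{-1}\le4^{-j\alpha}\le1$. Thus $f_\sigma\asymp1$ on the support of each $b_\nu$, and
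$$\int b_\nu^2\asymp c^2\alpha^28^{-j}m_j^{-6}\asymp c^2/n.$$
It follows that
$$h^2(f_\sigma,f_{\sigma'})\asymp\frac{c^2}n\,\#\{\nu:\sigma_\nu\ne\sigma_\nu'\}.$$
For small $c$, the $n$-fold product measures of neighboring $\sigma,\sigma'$ have squared Hellinger distance at most $1/2$. Assouad's lemma [T, §2.7.2] then shows that every estimator satisfies
$$\max_\sigma\mathbb E_\sigma h^2(\tilde f_n,f_\sigma)\gtrsim N/n\gtrsim n^{-2/3}(\log n)^{1/3}.$$
This completes the proof of Theorem 2. ∎
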